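\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\T{\mathbb{T}}\def\E{\mathbb{E}}
\def\P{\mathbb{P}}\def\F{\mathbb{F}}\def\G{\mathbb{G}}\def\Hb{\mathbb{H}}
\def\Ac{\mathcal{A}}\def\Fc{\mathcal{F}}\def\Gc{\mathcal{G}}\def\Lc{\mathcal{L}}
\def\Nc{\mathcal{N}}\def\Pc{\mathcal{P}}\def\Sc{\mathcal{S}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Global classical solutions of master equations without monotonicity:\\ one common Brownian motion is enough}
\author{Claude}
\date{Autonomous unpublished manuscript}
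\maketitle

\begin{abstract}
We prove that the master equation of a smooth second order mean field game on the torus has a unique classical solution, in any dimension and on any given horizon, once the players are exposed to a suitable common noise $\sigma(t,X_t)\,dW_t$. No monotonicity or smallness is required of the couplings. The Brownian motion $W$ is one-dimensional, and $\sigma$ is a trigonometric polynomial that is as small as desired in any prescribed $C^k$ norm in space. Its frequencies depend on bounds for the data. The proof combines It\^o's formula along flows of measures with a reduction to finitely many Fourier modes and averaging in time.

As consequences, the game has a pathwise unique equilibrium, adapted to $W$, and all closed-loop Nash equilibria of the $N$-player game converge to it. Costs and feedback controls converge at the rate $1/N$.
\end{abstract}

\section{Introduction}

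The master equation gives the value of a mean field game as a function of time, of the state of one player, and of the distribution of the population. A classical solution yields both uniqueness of the equilibrium and convergence of the $N$-player game \cite{CDLL}. In the measure variable, however, the equation is a nonlinear transport equation, and it can break down as the inviscid Burgers equation does. Smooth games may have several equilibria \cite{BF,BC}, and then no classical solution exists.

Classical solutions have been constructed in two main regimes. One is a short horizon \cite{CCP,MZZ}. The other is a sign condition on the data: Lasry--Lions monotonicity \cite{CDLL,CCD}, displacement monotonicity \cite{GMMZ}, or anti-monotonicity \cite{MZ}; see \cite{JM} for a recent result of this kind. It is a well-known question whether a common noise can replace these conditions, in the way that viscosity regularizes the Burgers equation \cite{CD,Del19,DO}. The obstacle is that a finite-dimensional Brownian motion adds a second order term of finite rank to an equation in infinitely many variables.

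\paragraph{Mean field games and regularization by noise}
Common noise is known to restore uniqueness when the equilibria lie in a finite-dimensional family. This covers linear-quadratic games \cite{FT} and finite state games with Wright--Fisher noise \cite{BCCD}. For general games with a continuum of states, the published results use infinite-dimensional noise. Delarue \cite{Del19} uses an Ornstein--Uhlenbeck forcing, which destroys the mean field structure. Delarue and Ouknine \cite{DO} preserve that structure, in dimension one, without idiosyncratic noise, and for costs that are convex in the state. They leave open higher dimensions, idiosyncratic noise, and the master equation. Hamilton--Jacobi equations of mean field control with an infinite-dimensional Laplacian are solved in Sobolev spaces in \cite{DMS}. A finite-dimensional noise is used in \cite{DM} for major-minor games, with monotone costs for the minor players. For general $N$-player games, limit points of closed-loop equilibria are weak mean field equilibria \cite{LL}, which need not be unique.

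\paragraph{Our work}
We consider players on the torus $\T^d$ with dynamics
\begin{equation}\label{state}
dX_t=\alpha_t\,dt+\sqrt{2\nu}\,dB_t+\sigma(t,X_t)\,dW_t ,
\end{equation}
where $\nu>0$, $B$ is idiosyncratic, and $W$ is a \emph{real} Brownian motion common to all players. Given smooth data and a horizon $T$, we exhibit arbitrarily small smooth vector fields $\sigma$ for which the master equation has a unique classical solution on $[0,T]$ (Theorem \ref{main}). If $W$ is allowed to have finitely many components, then $\sigma$ can be taken independent of time (Remark \ref{autonomous}). We deduce pathwise uniqueness among weak equilibria (Theorem \ref{verif}) and a rate of convergence for all closed-loop approximate Nash equilibria (Theorem \ref{nash}). We know of no earlier global classical solution for general non-monotone data on a continuous state space, with common noise of any dimension.

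The mechanism is visible in the equation $\partial_tU+\frac{\eps^2}{2}U_{zz}+UU_z=0$. Along the associated diffusion $U$ is a bounded martingale, so $\eps^2\E\int U_z^2\,dt$ is bounded. Hence $\int U_z\,dt$ has exponential moments, and these bound $U_z$. Three facts let us run this argument on the space of measures with a single noise.
\begin{itemize}
\item The nonlinear term involves the Lions derivative $\partial_\mu U$ only through its action on vector fields of a Sobolev space $\Hb^s$. Up to a small error, finitely many Fourier modes determine this action.
\item A rapidly oscillating $\sigma$ visits all these modes. The quadratic variation of a single martingale therefore controls all of them on average.
\item The equilibrium drift is bounded in $\Hb^s$ uniformly in the number of modes, although $\sigma$ is not (Lemma \ref{energy}). This lets us choose the number of modes \emph{after} the Lipschitz constant of $U$, and so close the estimates.
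\end{itemize}

\paragraph{Comparison with related works}
Marx \cite{Marx} observed that a smooth drift lies in the Cameron--Martin space of a transport noise with polynomially decaying Fourier coefficients. He deduced weak well-posedness of McKean--Vlasov equations from Girsanov's theorem. Our Fourier weights come from the same observation. Here, however, the drift is not in the range of the common noise and cannot be removed by shifting $W$.

Several other ingredients are borrowed. Continuing a forward-backward system by a gradient bound due to nondegeneracy is the strategy of \cite{Del02} in finite dimension. The principle that finitely many noisy modes can suffice is familiar from the ergodic theory of the Navier--Stokes equations \cite{EMS}. The Fourier computation in Lemma \ref{energy} is a dual form of negative Sobolev estimates for Kraichnan noise, as in \cite{CM}. The iteration along characteristics in Section \ref{secshort} follows \cite{BLL}. Section \ref{secnash} adapts the method of \cite{CDLL} to the weak formulation used in \cite{PT}.

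\paragraph{Cylindrical approach}
One step uses an idea of Guo, Pham and Wei \cite{GPW}: calculus along a flow of measures reduces to ordinary calculus for finitely many moments, provided that the approximation also controls derivatives. We use it to prove It\^o's formula for random flows (Proposition \ref{ito}). Second derivatives in the measure must converge too, so we replace their Stone--Weierstrass argument by Fej\'er means, which were used on spaces of measures in \cite{CeD}. Finitely many Fourier modes also appear in \eqref{reduction}, inside the nonlinear estimate. There we stop at a finite level instead of passing to the limit.

\paragraph{Outline of the paper}
Section \ref{secnot} fixes the function spaces. Section \ref{secmain} states and proves the main theorem. Section \ref{secmfg} applies it to the mean field game, and Section \ref{secnash} to the $N$-player game.

\section{Notations and Preliminaries}\label{secnot}

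We fix $d\ge1$, $T>0$, $\nu>0$, and integers
\[
r=d+4,\qquad s\ge 2d+8 .
\]
\begin{itemize}
\item The torus $\T^d=(\R/2\pi\Z)^d$ carries the normalized Lebesgue measure. We fix $\Lambda\ge1$ so large that
\begin{equation}\label{Lambda}
8^{s+1}\sum_{\xi\in\Z^d}\langle\xi\rangle^{-2s}\le\frac\nu8,\qquad\text{where }\langle\xi\rangle=(\Lambda^2+|\xi|^2)^{1/2}.
\end{equation}
\item For $k\in\Z$, $\Hb^k$ is the Sobolev space with norm $\|u\|_k^2=\sum_\xi\langle\xi\rangle^{2k}|\hat u(\xi)|^2$ and inner product $(\cdot,\cdot)_k$. We use the same notation for vector fields. The space $\Hb^{-k}$ is isometrically dual to $\Hb^k$, and $|(u,v)_k|\le\|u\|_{k+1}\|v\|_{k-1}$. For $k>d/2$, multiplication is continuous from $\Hb^k\times\Hb^{\pm k}$ to $\Hb^{\pm k}$.
\item $\Pc$ is the set of probability measures on $\T^d$. It is compact in $\Hb^{-k}$ for each $k>d/2$, and these spaces all induce the weak topology on it. We put $E=\{h\in\Hb^{-r}:\hat h(0)=0\}$. Multiples of differences of probability measures are dense in $E$. The map $y\mapsto\delta_y$ is $C^3$ with values in $\Hb^{-r}$.
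\item For a smooth vector field $\sigma(t,x)$, we put $|\sigma|_k=\sup_t\sum_\xi(1+|\xi|)^k|\hat\sigma(t,\xi)|$ and
\[
\Ac_t\varphi=\nu\Delta\varphi+\tfrac12\sigma^\top\nabla^2\varphi\,\sigma,\qquad S_th=\dv(\sigma(t,\cdot)h).
\]
The $L^2$ adjoint of $\Ac_t$ is $\Ac_t^*$.
\end{itemize}

\paragraph{Smooth functions of probability measures}

\begin{Definition}\label{smooth}
Let $Y$ be a Banach space. A map $\Phi:\Pc\to Y$ belongs to $C_b^\infty(\Pc;Y)$ if there are bounded maps $D^n\Phi$ from $\Pc$ to the space of continuous $n$-linear maps $E^n\to Y$, with $D^0\Phi=\Phi$, such that for all $n\geq 0$
\begin{equation}\label{taylor}
\big\|D^n\Phi(\mu')-D^n\Phi(\mu)-D^{n+1}\Phi(\mu)[\mu'-\mu,\cdot\,]\big\|\le C_n\|\mu'-\mu\|_{-r}^2 .
\end{equation}
We let $\Sc=\bigcap_kC_b^\infty(\Pc;\Hb^k)$ and view its elements as functions of $(x,\mu)$. We write $[\Phi]_{n,k}$ for the supremum over $\mu$ of the norm of $D^n\Phi(\mu):E^n\to\Hb^k$. For a compact interval $I$, $\Sc(I)$ is the set of continuous maps $U:I\times\Pc\to L^2(\T^d)$ such that $U(t)\in\Sc$ and $\sup_t[U(t)]_{n,k}<\infty$ for all $n,k$.
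\end{Definition}

The derivatives are unique by density, and the chain and product rules hold. Integrating along segments shows that one may take $C_n=\frac12\sup\|D^{n+2}\Phi\|$. The usual linear and Lions derivatives are
\[
\frac{\delta\Phi}{\delta\mu}(\mu,y)=D\Phi(\mu)[\delta_y-1],\qquad
\partial_\mu\Phi=\nabla_y\frac{\delta\Phi}{\delta\mu},\qquad
\partial^2_\mu\Phi=\nabla_y\nabla_{y'}D^2\Phi(\mu)[\delta_y-1,\delta_{y'}-1].
\]
In particular $\int\beta\cdot\partial_\mu\Phi\,d\mu=-D\Phi(\mu)[\dv(\beta\mu)]$. Conversely, suppose that $\Phi(x,\mu)$ has linear derivatives of all orders, and that these are jointly continuous together with all their spatial derivatives. Then $\Phi\in\Sc$.

\begin{Lemma}\label{closure}
Let $\Phi_i\to\Phi$ in $C(\Pc;L^2)$, with $\sup_i[\Phi_i]_{n,k}<\infty$ for all $n,k$. Then $\Phi\in\Sc$ and $[\Phi]_{n,k}\le\liminf_i[\Phi_i]_{n,k}$. Moreover $D^n\Phi_i(\mu)[h]\to D^n\Phi(\mu)[h]$ in every $\Hb^k$, uniformly in $\mu$, for each $h\in E^n$. In particular, if $U\in\Sc(I)$, then $(t,\mu,h)\mapsto D^nU(t,\mu)[h]\in\Hb^k$ is continuous.
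\end{Lemma}

\begin{proof}
For $n=0$ the convergence follows by interpolation in $k$. For $\Psi\in C^\infty_b(\Pc;Y)$ and $\lambda\in(0,1]$, expanding $\Psi$ at $\mu+\lambda(\mu'-\mu)$ and at $\mu+\lambda(\mu''-\mu)$ gives
\[
\|D\Psi(\mu)[\mu'-\mu'']\|\le2\lambda^{-1}\sup\|\Psi\|+C\lambda\sup\|D^2\Psi\| .
\]
Apply this to $\Psi=D^{n-1}(\Phi_i-\Phi_{i'})[h_2,\dots,h_n]$. By induction on $n$ and density, $D^n\Phi_i(\cdot)[h]$ is uniformly Cauchy. The bounds and \eqref{taylor} pass to the limit.
\end{proof}

\section{The Master Equation with a One-Dimensional Common Noise}\label{secmain}

\subsection{Main Theorem and a Variant}

The data are a Hamiltonian $H(x,p,\mu)\in\R$, a drift $b(x,p,\mu)\in\R^d$ and a terminal cost $G(x,\mu)$. In a mean field game $b=-\nabla_pH$, but this relation is not needed in this section.

\medskip
\noindent{\bf (H)} $G\in\Sc$. For all $k$ and $R$, the maps $\mu\mapsto H(\cdot,\cdot,\mu)$ and $\mu\mapsto b(\cdot,\cdot,\mu)$ belong to $C_b^\infty\big(\Pc;C^k(\T^d\times\{|p|\le R\})\big)$. Moreover $|\nabla_xH(x,p,\mu)|\le C(1+|p|)$.
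\medskip

For instance, {\bf (H)} holds for $H=\frac12|p|^2-f(x,(\rho*\mu)(x))$, $b=-p$ and $G=g(x,(\rho*\mu)(x))$, with any smooth $f,g,\rho$.

Write $b^U(t,x,\mu)=b(x,\nabla U(t,x,\mu),\mu)$. The master equation is
\begin{align}
&\partial_tU+\Ac_tU-H(x,\nabla U,\mu)
+\int\Big(\Ac_t\frac{\delta U}{\delta\mu}(y)+b^U(t,y,\mu)\cdot\partial_\mu U(y)\Big)\mu(dy)\nonumber\\
&\quad+\sigma(t,x)\cdot\nabla_x\!\int\sigma(t,y)\cdot\partial_\mu U(y)\,\mu(dy)
+\frac12\iint\sigma(t,y)^\top\partial_\mu^2U(y,y')\,\sigma(t,y')\,\mu(dy)\mu(dy')=0,\label{master}
\end{align}
where $\Ac_t$ acts on $y$ inside the integral. A \emph{classical solution} on $I$ is a function $U\in\Sc(I)$ which has a jointly continuous derivative $\partial_tU$ and satisfies \eqref{master} at every point. Set
\begin{align*}
V_t\Phi(\mu)&=-D\Phi(\mu)[S_t\mu],\\
\Lc_t^\beta\Phi&=\Ac_t\Phi+\sigma\cdot\nabla V_t\Phi+D\Phi[\Ac_t^*\mu-\dv(\beta\mu)]+\tfrac12D^2\Phi[S_t\mu,S_t\mu].
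\end{align*}
Then \eqref{master} reads $\partial_tU+\Lc_t^{b^U}U=H(x,\nabla U,\mu)$.

We now define the noise. Given $M\ge1$, let $e_1,\dots,e_\ell$ be the vector fields obtained by multiplying a coordinate vector of $\R^d$ by one of the functions $1$, $\sqrt2\cos(\xi\cdot x)$, $\sqrt2\sin(\xi\cdot x)$. Here $\xi\in\Z^d$, $0<|\xi|\le M$, and one $\xi$ is taken from each pair $\pm\xi$. Let $\xi_j$ be the frequency of $e_j$. For $\eps,\delta\in(0,1]$, put
\begin{equation}\label{noise}
\sigma_j=\eps(1+|\xi_j|^2)^{-s/2}e_j,\qquad
\sigma(t,x)=\sqrt2\sum_{j=1}^\ell\cos\Big(\frac{2\pi jt}{\delta}\Big)\sigma_j(x).
\end{equation}
For fixed $M$, every $|\sigma|_k$ is bounded independently of $\delta$. Moreover
\begin{equation}\label{small}
|\sigma|_{s-d-1}\le C(d,s)\,\eps\qquad\text{for all $M$ and $\delta$},
\end{equation}
and $s-d-1\ge r+3$.

\begin{Theorem}[Global well-posedness]\label{main}
Assume {\bf (H)} and let $\eps\in(0,1]$. There is $M_0$, and for each $M\ge M_0$ there is $\delta_0>0$, such that the following holds for $\delta\le\delta_0$. The master equation \eqref{master}, with $\sigma$ given by \eqref{noise} and $U(T)=G$, has a unique classical solution on $[0,T]$. The seminorms $[U(t)]_{0,s+1}$ and $[U(t)]_{1,s+1}$ are bounded independently of $t$, $M$ and $\delta$.
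\end{Theorem}

\begin{Remark}
Since $s$ and $\eps$ are arbitrary, \eqref{small} makes $\sup_t\|\sigma(t,\cdot)\|_{C^k}$ as small as we like, for any given $k$. The thresholds $M_0$ and $\delta_0$ depend on $\eps$, $s$, $d$, $\nu$, $T$ and the bounds in {\bf (H)}. We do not claim that one fixed $\sigma$ works for all data. The proof uses both $\nu>0$ and the smoothness of the couplings, so it does not cover first order games or local couplings.
\end{Remark}

\begin{Remark}[Time-independent noise]\label{autonomous}
The theorem also holds, for $M\geq M_0$, if $\sigma\,dW$ is replaced by $\sum_{j\le\ell}\sigma_j\,dW^j$ with independent Brownian motions $W^j$. Each expression that is quadratic in $\sigma$ is then summed over $j$, and $|\sigma|_k$ is replaced by $\sum_j|\sigma_j|_k$, which still satisfies \eqref{small}. The proof below applies with these changes. The periodic quadratic forms in it now equal their means, so Lemma \ref{average} is not needed.
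\end{Remark}

\subsection{It\^o's Formula and the Flow of Measures}

In this subsection and in Section \ref{secshort}, $\sigma$ is any smooth vector field on $[0,T]\times\T^d$.

\begin{Proposition}[It\^o's formula]\label{ito}
Let $\Phi\in\Sc(I)$ have a jointly continuous derivative $\partial_t\Phi$. Let $(\mathsf B^l)$ be finitely many independent Brownian motions. Let $(X,\mu)$ be a continuous process in $\T^d\times\Pc$ with
\[
dX_t=\alpha_t\,dt+\sum_l\theta^l_t\,d\mathsf B^l_t,\qquad
d\mu_t=a_t\,dt+\sum_l\zeta^l_t\,d\mathsf B^l_t\quad\text{in }\Hb^{-r}.
\]
Assume that the coefficients are progressive, that $a$ and $\zeta^l$ take values in $E$, and that $|\alpha|+\|a\|_{-r}+\sum_l(|\theta^l|^2+\|\zeta^l\|^2_{-r})$ is a.s.\ integrable on $I$. Then
\begin{align*}
d\Phi(t,X_t,\mu_t)={}&\big(\partial_t\Phi+\alpha\cdot\nabla\Phi+D\Phi[a]\big)dt+\sum_l\big(\theta^l\cdot\nabla\Phi+D\Phi[\zeta^l]\big)d\mathsf B^l_t\\
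&+\frac12\sum_l\Big((\theta^l)^\top\nabla^2\Phi\,\theta^l+2\theta^l\cdot\nabla D\Phi[\zeta^l]+D^2\Phi[\zeta^l,\zeta^l]\Big)dt .
\end{align*}
\end{Proposition}

\begin{proof}
Let $F_n$ be the Fej\'er kernel on $\T^d$ and $\Pi_nh=(1-\frac1n)F_n*h+\frac1n\hat h(0)$. The operator $\Pi_n$ maps $\Pc$ into the set of strictly positive trigonometric polynomials of mean one and degree at most $n$ in each variable. This set is contained in $\Pc$ and is open in a finite-dimensional affine space. By \eqref{taylor} and Lemma \ref{closure}, the restriction of $\Phi$ to it is $C^{1,2}$. Thus $\Phi(t,x,\Pi_n\mu)$ is a cylindrical function, and the finite-dimensional It\^o formula gives the claim with $(\mu,a,\zeta^l)$ replaced by $(\Pi_n\mu,\Pi_na,\Pi_n\zeta^l)$.

The $\Pi_n$ are contractions of $\Hb^{-r}$ that converge strongly to the identity. The derivatives of $\Phi$ are bounded and continuous. Dominated convergence for Lebesgue and stochastic integrals concludes the proof.
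\end{proof}

\begin{Lemma}\label{linear}
Let $k\in\Z$, $p\ge2$ and $h\in\Hb^k$. Let $R_t:\Hb^k\to\Hb^{k-1}$ be progressive linear operators of norm at most $c$, and let $\varphi$ be progressive with $\E(\int\|\varphi\|_{k-1}^2dt)^{p/2}<\infty$. Then
\begin{equation}\label{lin}
dz_t=(\Ac_t^*z_t+R_tz_t+\varphi_t)\,dt-S_tz_t\,dW_t,\qquad z_{t_0}=h,
\end{equation}
has a unique solution with paths in $C([t_0,T];\Hb^k)\cap L^2([t_0,T];\Hb^{k+1})$, and
\[
\E\sup_t\|z_t\|_k^p+\E\Big(\int\|z_t\|_{k+1}^2dt\Big)^{p/2}\le C\|h\|_k^p+C\,\E\Big(\int\|\varphi_t\|_{k-1}^2dt\Big)^{p/2}.
\]
If $\varphi=0$, then also $\E\|z_t\|_k^2\le e^{C(t-t_0)}\|h\|_k^2$. The constant $C$ depends on $R$ and $\sigma$ only through $c$ and $|\sigma|_{|k|+3}$.
\end{Lemma}

\begin{proof}
Let $\langle\nabla\rangle$ be the Fourier multiplier with symbol $\langle\xi\rangle$. The operator $\langle\nabla\rangle^kS\langle\nabla\rangle^{-k}-S$ has Fourier matrix
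\[
i\xi\cdot\hat\sigma(\xi-\xi')\big(\langle\xi\rangle^k\langle\xi'\rangle^{-k}-1\big).
\]
By the mean value theorem and the inequality $\langle\xi\rangle\le(1+|\xi-\xi'|)\langle\xi'\rangle$, this is at most $C(1+|\xi-\xi'|)^{|k|+3}|\hat\sigma(\xi-\xi')|$ in modulus. So the operator is bounded on $L^2$. The sum of $S$ and its $L^2$ adjoint is multiplication by $\dv\sigma$. Hence the adjoint of $S$ in $\Hb^k$ is $-S$ plus an operator bounded on $\Hb^k$. Since $\Ac^*z=\nu\Delta z+\frac12S^2z+\frac12\dv((\sigma\cdot\nabla\sigma)z)$, we obtain
\begin{equation}\label{coercive}
2(z,\Ac^*z)_k+\|Sz\|_k^2\le-2\nu\|z\|_{k+1}^2+C\|z\|_k\|z\|_{k+1},\qquad|(z,Sz)_k|\le C\|z\|_k^2 .
\end{equation}
Thus \eqref{lin} is a linear equation with bounded coercive operators in the triple $\Hb^{k+1}\subset\Hb^k\subset\Hb^{k-1}$. Such an equation has a unique solution, and It\^o's formula holds for its squared norm \cite{KR}. It gives
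\[
d\|z\|_k^2+\nu\|z\|_{k+1}^2dt\le C\big(\|z\|_k^2+\|\varphi\|_{k-1}^2\big)dt-2(z,Sz)_k\,dW .
\]
The estimates follow by localization, the second bound in \eqref{coercive}, and the inequalities of Burkholder--Davis--Gundy and Gronwall.
\end{proof}

Let $\beta$ be a vector field with components in $\Sc(I)$, and put $\Nc(t,\mu)=-\dv(\beta(t,\cdot,\mu)\mu)$. For $t_0\in I$, consider
\begin{equation}\label{FP}
d\mu_t=\big(\Ac_t^*\mu_t+\Nc(t,\mu_t)\big)dt-S_t\mu_t\,dW_t,\qquad\mu_{t_0}=\mu\in\Pc .
\end{equation}

\begin{Lemma}\label{flow}
Equation \eqref{FP} has a pathwise unique continuous $\Pc$-valued solution, which is adapted to $W$ and Markov. For each $p\geq2$, the map from $\mu$ to this solution belongs to $C_b^\infty(\Pc;L^p(\Omega;C_t\Hb^{-r}))$, uniformly in $t_0$. Its derivatives $z^{(n)}$ satisfy
\begin{align}
\E\|z^{(1)}_t[h]\|_{-r}^2&\le e^{C(t-t_0)}\|h\|_{-r}^2,\label{z1}\\
\E\sup_t\|z_t^{(n)}[h_1,\dots,h_n]\|_{-r}^2&\le C\Big(1+\int_{t_0}^{\max I}[\beta(t)]_{n,r}^2\,dt\Big)\prod_i\|h_i\|_{-r}^2,\qquad n\ge2.\label{zn}
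\end{align}
The constants depend on $\beta$ only through $\sup_t[\beta(t)]_{n',r}$, with $n'\le1$ in \eqref{z1} and $n'<n$ in \eqref{zn}. The $L^p$ bounds on $z^{(n)}$ involve only $n'\le n$.
\end{Lemma}

\begin{proof}
The field $\beta$ is Lipschitz in $x$, and Lipschitz in $\mu$ for the Wasserstein distance. So the conditional McKean--Vlasov equation \eqref{state}, with $\alpha_t=\beta(t,X_t,\mu_t)$ and $\mu_t=\mathrm{Law}(X_t\,|\,W)$, has a strong solution \cite[Vol.~II, Section 2.1]{CD}. Its conditional laws solve \eqref{FP}.

We have $\Nc(t,\cdot)\in C^\infty_b(\Pc;\Hb^{-r-1})$, with $\|D^n\Nc\|\le C([\beta]_{n,r}+[\beta]_{n-1,r})$ for $n\geq1$. We extend $D\Nc$ by zero on constants. The difference of two solutions solves \eqref{lin} with $k=-r$, $\varphi=0$ and $R_t=\int_0^1D\Nc(t,\mu_t+\lambda(\mu_t'-\mu_t))\,d\lambda$. Lemma \ref{linear} gives uniqueness and Lipschitz dependence on $\mu$ in every $L^p$. The Markov property follows.

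Define $z^{(n)}$ recursively by \eqref{lin} with $R_t=D\Nc(t,\mu_t)$. For $n=1$, take the initial value $h_1$ and $\varphi=0$. For $n\ge2$, take the initial value $0$ and
\[
\varphi_t=\sum_{\pi}D^{|\pi|}\Nc(t,\mu_t)\Big[\big(z_t^{(|P|)}[h_P]\big)_{P\in\pi}\Big],
\]
where $\pi$ ranges over the partitions of $\{1,\dots,n\}$ with at least two blocks. Lemma \ref{linear} and H\"older's inequality give all the stated bounds by induction. Note that $[\beta]_{n,r}$ enters only through the partition into singletons.

It remains to check \eqref{taylor}. Put $z^{(0)}_t=\mu_t$ and normalize $\|h_i\|_{-r}=1$. The process $z^{(n)}(\mu')-z^{(n)}(\mu)-z^{(n+1)}(\mu)[\mu'-\mu,\cdot\,]$ solves \eqref{lin} with the same $R_t$ and zero initial value. Its source is $O(\|\mu'-\mu\|_{-r}^2)$ in every $L^p$. This follows from \eqref{taylor} for $\Nc$, the induction hypothesis, and the Lipschitz dependence of $z^{(n)}$ on $\mu$. For $n\geq1$ the latter holds because $z^{(n)}(\mu')-z^{(n)}(\mu)$ solves the same equation with a source that is $O(\|\mu'-\mu\|_{-r})$. Lemma \ref{linear} concludes.
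\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first solve the equation on intervals whose length does not depend on $\delta$. We then prove an a priori estimate that allows us to repeat this step until we reach time $0$.

We use two standard facts on composition in Sobolev spaces \cite[Chapter 13, Section 3]{Tay}. Let $k-1>d/2$. First, the map $(u,\mu)\mapsto H(\cdot,\nabla u,\mu)$ is smooth from $\Hb^k\times\Pc$ to $\Hb^{k-1}$, and each of its derivatives is bounded on bounded sets. Second, Moser's inequality holds:
\begin{equation}\label{moser}
\|H(\cdot,\nabla u,\mu)\|_{k-1}\le C_k(\|\nabla u\|_\infty)\,(1+\|u\|_k).
\end{equation}
The same is true for $b$.

\subsubsection{Solutions on Short Intervals}\label{secshort}

\begin{Proposition}\label{local}
For each $K\ge1$ there is $\tau>0$, depending on $\sigma$ only through a bound for $|\sigma|_{s+4}$, with the following property. Let $I=[t_*,t_1]\subset[0,T]$ have length at most $\tau$, and let $g\in\Sc$ satisfy $[g]_{0,s+1},[g]_{1,s+1}\le K$. Then there is a classical solution on $I$ with $U(t_1)=g$, and
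\begin{equation}\label{ball}
[U(t)]_{0,s+1}\le K+1,\qquad[U(t)]_{1,s+1}\le K+1,\qquad t\in I.
\end{equation}
Each $\sup_t[U(t)]_{n,k}$ is bounded in terms of $K$, the data, and upper bounds for finitely many of the seminorms $[g]_{n',k'}$ and $|\sigma|_{k'}$. On any interval, a classical solution is determined by its terminal value.
\end{Proposition}

\begin{proof}
\emph{Step 1: the linear problem.} Let $\bar U\in\Sc(I)$ and $f(t,x,\mu)=-H(x,\nabla\bar U(t,x,\mu),\mu)$. Let $\mu_t$ solve \eqref{FP} with $\beta=b^{\bar U}$. Let $X^x$ solve \eqref{state} with $\alpha=0$ and $X^x_{t_0}=x$. Define
\[
\Psi\bar U(t_0,x,\mu)=\E\Big[g(X^x_{t_1},\mu_{t_1})+\int_{t_0}^{t_1}f(t,X^x_t,\mu_t)\,dt\Big].
\]
For a smooth function $h$, the process $\rho_t=\int h(x)\,\mathrm{Law}(X_t^x\,|\,W)\,dx$ solves \eqref{lin} with $R=0$ and $\varphi=0$. Apply Lemma \ref{linear} to $\rho$ in $\Hb^{-k}$, where $k\ge s+1$. By duality, all $W$-measurable random fields $\chi$ and $\psi_t$ satisfy
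\begin{equation}\label{dual}
\Big\|\E\Big[\chi(X^\cdot_{t_1})+\int_{t_0}^{t_1}\psi_t(X_t^\cdot)\,dt\Big]\Big\|_k
\le e^{C(t_1-t_0)}\big(\E\|\chi\|_k^2\big)^{1/2}+C\Big(\E\int_{t_0}^{t_1}\|\psi_t\|_{k-1}^2dt\Big)^{1/2}.
\end{equation}
The process $X^x$ does not depend on $\mu$. So Lemma \ref{flow}, the chain rule and \eqref{dual} show that $U=\Psi\bar U$ satisfies $\sup_t[U(t)]_{n,k}<\infty$ for all $n,k$.

For $t'>t_0$, the Markov property and Proposition \ref{ito}, applied to the time-independent function $U(t')$, give
\[
U(t_0,x,\mu)-U(t',x,\mu)=\E\int_{t_0}^{t'}\big(\Lc^\beta_tU(t')+f(t)\big)(X_t^x,\mu_t)\,dt .
\]
The integrand is bounded, so $U$ is Lipschitz in time and $U\in\Sc(I)$. By Lemma \ref{closure}, the function $\Lc^\beta_tU(t')+f(t)$ is then continuous in $(t,t',x,\mu)$. Dividing by $t'-t_0$, we find that $\partial_tU$ exists, is continuous, and equals $-\Lc_t^\beta U-f$. Hence the fixed points of $\Psi$ are classical solutions. Conversely, classical solutions are fixed points by Proposition \ref{ito}.

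\emph{Step 2: bounds.} Suppose that $\bar U$ satisfies \eqref{ball}. By \eqref{dual} and \eqref{z1},
\[
[\Psi\bar U(t)]_{n,s+1}\le e^{C\tau}K+C\sqrt\tau,\qquad n=0,1,
\]
where $C$ depends only on $K$, $|\sigma|_{s+4}$ and the data. We fix $\tau$ so that the right side is at most $K+1$.

Next let $n\ge0$ and $k\ge s+1$. We claim that
\begin{equation}\label{tame}
[\Psi\bar U(t_0)]_{n,k}^2\le C+C\int_{t_0}^{t_1}[\bar U(t)]_{n,k}^2\,dt,
\end{equation}
where $C$ depends on $\bar U$ only through $K$ and $\sup_t[\bar U(t)]_{n',k}$ for $n'<n$. Indeed, with such a constant,
\[
[f(t)]_{n,k-1}+[\beta(t)]_{n,r}\le C\big(1+[\bar U(t)]_{n,k}\big).
\]
This is \eqref{moser} if $n=0$ and the chain rule if $n\ge1$. Together with \eqref{dual} and \eqref{z1}, it proves \eqref{tame} for $n\le1$. For $n\ge2$, the $n$-th derivative of $f(t,\cdot,\mu_t)$ in the initial measure is
\[
D^nf[z^{(1)},\dots,z^{(1)}]+Df[z^{(n)}]+\text{terms with derivatives of order less than }n .
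\]
The same expansion holds for $g(\cdot,\mu_{t_1})$. So \eqref{tame} follows from \eqref{zn} and \eqref{dual}.

Let $U^0=g$ and $U^{i+1}=\Psi U^i$. All $U^i$ satisfy \eqref{ball}. By induction on $n$, and then on $i$, \eqref{tame} yields $[U^i(t)]_{n,k}^2\le Ce^{C(t_1-t)}$ with $C$ independent of $i$.

\emph{Step 3: convergence and uniqueness.} Let $\bar U,\bar U'\in\Sc(I)$, with flows $\mu_t,\mu_t'$ started from the same point. Their difference solves \eqref{lin} with $R_t$ as in the proof of Lemma \ref{flow} and with source $(\Nc-\Nc')(t,\mu_t')$. The $\Hb^{-r-1}$ norm of this source is at most $C[\bar U(t)-\bar U'(t)]_{0,s+1}$. By Lemma \ref{linear} and \eqref{dual},
\[
[\Psi\bar U(t_0)-\Psi\bar U'(t_0)]_{0,s+1}^2\le C\int_{t_0}^{t_1}[\bar U(t)-\bar U'(t)]_{0,s+1}^2\,dt .
\]
Here $C$ depends on $\bar U,\bar U'$ only through the seminorms in \eqref{ball}, and $I$ need not be short. Gronwall's lemma gives uniqueness. Iterating the inequality shows that $U^i$ converges uniformly in $\Hb^{s+1}$. By Lemma \ref{closure}, the limit lies in $\Sc(I)$ and inherits the bounds of Step 2. By the last inequality it is a fixed point.
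\end{proof}

\subsubsection{An Averaged Energy Inequality}

From now on $\sigma$ is given by \eqref{noise}. We say that a process $y$ on $[t_0,T]$, with values in a Hilbert space $Y$, has \emph{size at most $a$ in $Y$} if there is a function $\phi\ge0$ such that
\[
\sup_t\E\|y_t\|_Y^2\le a^2,\qquad\E\|y_{t'}-y_t\|_Y^2\le\int_t^{t'}\phi\quad(t<t'),\qquad\int_{t_0}^T\phi\le a^2 .
\]

\begin{Lemma}\label{average}
Let $Q_t$ be a continuous $\delta$-periodic family of quadratic forms on $Y$, of norm at most $c$ and with mean $\bar Q$. If $y$ has size at most $a$ in $Y$, then
\[
\Big|\E\int_{t_0}^T(Q_t-\bar Q)(y_t)\,dt\Big|\le(4\sqrt T+2)\,c\,a^2\sqrt\delta .
\]
\end{Lemma}

\begin{proof}
Cut $[t_0,T]$ into at most $T/\delta$ intervals $I_i$ of length $\delta$ and a shorter remainder. The remainder contributes at most $2ca^2\delta$. On $I_i$, the integral vanishes if $y$ is frozen at the left endpoint. Freezing produces an error of at most $4ca\delta(\int_{I_i}\phi)^{1/2}$. Sum over $i$ and use the Cauchy--Schwarz inequality.
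\end{proof}

In the next lemma it is essential that $\eta$ and $C$ do not depend on $M$.

\begin{Lemma}\label{energy}
There are $\eta\in(0,1]$ and $C$, depending only on $d,s,\nu$, with the following property. Suppose that
\begin{equation}\label{backward}
dy_t=(-\Ac_ty_t-\sigma\cdot\nabla v_t+\varphi_t)\,dt+v_t\,dW_t\qquad\text{on }[t_0,T].
\end{equation}
Assume that $y,v,\varphi$ are progressive and bounded in every $\Hb^k$, that $y_{t_0}$ is deterministic, and that $y$ has size at most $a$ in $\Hb^{s+2}$. Then
\begin{align*}
\|y_{t_0}\|_{s+1}^2+\frac\eta2\,\E\int_{t_0}^T\|v_t\|_{s+1}^2dt
\le{}&\E\|y_T\|_{s+1}^2+C_Ma^2\sqrt\delta\\
&+\E\int_{t_0}^T\Big(C\|y_t\|_{s+1}^2-\nu\|y_t\|_{s+2}^2-2(y_t,\varphi_t)_{s+1}\Big)dt,
\end{align*}
where $C_M$ may depend on $M$ and $T$ but not on $\delta$.
\end{Lemma}

\begin{proof}
Write $\tilde y=\langle\nabla\rangle^{2s+2}y$. Then $(y,\sigma\cdot\nabla v)_{s+1}=-\int\dv(\sigma\tilde y)\,v\,dx$, so that
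\[
2(y,\sigma\cdot\nabla v)_{s+1}\le(1+\eta)\|\dv(\sigma\tilde y)\|_{-s-1}^2+\big(1-\tfrac\eta2\big)\|v\|_{s+1}^2 .
\]
It\^o's formula for $\|y_t\|_{s+1}^2$ therefore gives
\[
\|y_{t_0}\|_{s+1}^2+\frac\eta2\,\E\int\|v_t\|_{s+1}^2dt\le\E\|y_T\|_{s+1}^2+\E\int\big(Q_t(y_t)-2(y_t,\varphi_t)_{s+1}\big)dt,
\]
where
\[
Q_t(y)=2(y,\Ac_ty)_{s+1}+(1+\eta)\|\dv(\sigma(t,\cdot)\tilde y)\|_{-s-1}^2 .
\]
These forms are $\delta$-periodic, and they are bounded on $\Hb^{s+2}$ independently of $\delta$. By Lemma \ref{average}, it suffices to prove that
\begin{equation}\label{Qbar}
\bar Q(y)\le-\nu\|y\|_{s+2}^2+C\|y\|_{s+1}^2 .
\end{equation}

Let $q(\xi)=\eps^2(1+|\xi|^2)^{-s}\mathbf 1_{|\xi|\le M}$ and $\kappa=\sum_\xi q(\xi)$. The functions $\sqrt2\cos(2\pi j\,\cdot)$ are orthonormal on $[0,1]$. Hence the time average of $\sigma(t,x)\otimes\sigma(t,x')$ is
\[
\sum_j\sigma_j(x)\otimes\sigma_j(x')=\sum_\xi q(\xi)e^{i\xi\cdot(x-x')}I_d .
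\]
It follows that
\[
\bar Q(y)=\sum_\xi\langle\xi\rangle^{2s+2}|\hat y(\xi)|^2\Big(-(2\nu+\kappa)|\xi|^2+(1+\eta)\Sigma(\xi)\Big),\qquad
\Sigma(\xi)=\sum_{\zeta\in\Z^d}q(\xi-\zeta)\,|\zeta|^2\frac{\langle\xi\rangle^{2s+2}}{\langle\zeta\rangle^{2s+2}} .
\]
We split $\Sigma(\xi)$ into two parts.

On the ball $|\zeta-\xi|\le|\xi|/2$, the function $\zeta\mapsto|\zeta|^2\langle\xi\rangle^{2s+2}\langle\zeta\rangle^{-2s-2}$ has gradient at most $C|\xi|$, and it equals $|\xi|^2$ at the center. Since $\sum_\zeta|\zeta|q(\zeta)\le C$, this part is at most $\kappa|\xi|^2+C|\xi|$.

Outside this ball, $q(\xi-\zeta)\le4^s(1+|\xi|^2)^{-s}$. So this part is at most
\[
4^s\frac{\langle\xi\rangle^{2s+2}}{(1+|\xi|^2)^s}\sum_\zeta\langle\zeta\rangle^{-2s}\le\frac\nu8|\xi|^2+C .
\]
Here we used \eqref{Lambda}, and the fact that the fraction is at most $2^{s+1}|\xi|^2$ when $|\xi|\ge\Lambda$.

Thus $\Sigma(\xi)\le(\kappa+\nu/4)|\xi|^2+C$. Choose $\eta\le1$ with $\eta\sum_\xi(1+|\xi|^2)^{-s}\le\nu/2$. Then $(1+\eta)\Sigma(\xi)\le(\kappa+\nu)|\xi|^2+C$, which proves \eqref{Qbar}.
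\end{proof}

\subsubsection{The A Priori Lipschitz Estimate}

\begin{Proposition}\label{apriori}
There are constants $K\ge\max(1,[G]_{0,s+1},[G]_{1,s+1})$ and $M_0$ with the following property. For every $M\ge M_0$ and every family of numbers $(c_{n,k})$, there is $\delta_0>0$ such that the following holds for $\delta\le\delta_0$. If $U$ is a classical solution on some interval $I=[t_*,T]$, with $U(T)=G$ and
\[
[U(t)]_{1,s+1}\le K+1,\qquad[U(t)]_{n,k}\le c_{n,k}\qquad\text{for all }t\in I\text{ and all }n,k,
\]
then $[U(t)]_{0,s+1}\le K$ and $[U(t)]_{1,s+1}\le K$ for all $t\in I$.
\end{Proposition}

\begin{proof}
The constants $C,C_0,C_1,\dots$ depend only on $d,s,\nu,T,\eps$ and the bounds in {\bf (H)}. In particular they do not depend on $K$, $M$, $\delta$ or $(c_{n,k})$. The constant $C_*$ may also depend on $M$ and $(c_{n,k})$, but not on $\delta$. We choose $\delta_0$ so that each of the three error terms $C_*\sqrt\delta$ below is at most $1$. The constants $K$ and $M_0$ are fixed at the end.

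Fix $(t_0,\mu)\in I\times\Pc$, and let $\mu_t$ solve \eqref{FP} with $\beta=b^U$.

\medskip
\emph{Step 1: the spatial gradient.} Let $X$ solve \eqref{state} from $X_{t_0}=x$, with $\alpha_t=-\nabla_pH(X_t,P_t,\mu_t)$ and $P_t=\nabla U(t,X_t,\mu_t)$. Differentiate \eqref{master} in $x_i$ and apply Proposition \ref{ito}. With $Z=\nabla^2U\,\sigma+V_t\nabla U$, we get
\[
dP^i_t=\big(\partial_{x_i}H(X_t,P_t,\mu_t)-\partial_{x_i}\sigma\cdot Z\big)dt+Z^i\,dW_t+\sqrt{2\nu}\,\nabla\partial_{x_i}U\cdot dB_t .
\]
The drift of $|P|^2$ is at least $2P\cdot\nabla_xH-\|\nabla\sigma\|_\infty^2|P|^2$. By {\bf (H)} and \eqref{small}, this is at least $-C(1+|P|^2)$. Hence $|\nabla U|\le C$.

\medskip
\emph{Step 2: spatial regularity.} By Proposition \ref{ito} and \eqref{master}, $u_t=U(t,\cdot,\mu_t)$ solves \eqref{backward} with
\[
v_t=V_tU(t,\cdot,\mu_t),\qquad\varphi_t=H(\cdot,\nabla u_t,\mu_t).
\]
The process $u$, its drift and its diffusion coefficient are bounded by $C_*$ in $\Hb^{s+2}$. So $u$ has size at most $C_*$ there. By Step 1 and \eqref{moser},
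\[
-2(u,\varphi)_{s+1}\le\nu\|u\|_{s+2}^2+\nu^{-1}\|\varphi\|_s^2\le\nu\|u\|_{s+2}^2+C(1+\|u\|_{s+1}^2).
\]
Lemma \ref{energy} gives
\[
\|U(t_0,\cdot,\mu)\|_{s+1}^2+\frac\eta2\,\E\int_{t_0}^T\|v_t\|_{s+1}^2dt\le C+C\int_{t_0}^T[U(t)]_{0,s+1}^2dt+C_*\sqrt\delta .
\]
Taking the supremum over $\mu$ and applying Gronwall's lemma, we obtain
\begin{equation}\label{C0}
[U(t_0)]_{0,s+1}\le C_0,\qquad\E\int_{t_0}^T\|v_t\|_{s+1}^2dt\le C_0 .
\end{equation}

\medskip
\emph{Step 3: one martingale controls the Lions derivative.} Put $V^jU(t,\mu)=-DU(t,\mu)[\dv(\sigma_j\mu)]$, so that
\[
v_t=\sqrt2\sum_j\cos(2\pi jt/\delta)\,V^jU(t,\mu_t).
\]
We first check that
\begin{equation}\label{holder}
\|V^jU(t,\mu)-V^jU(t',\mu')\|_{s+1}\le C_*\big(|t-t'|^{1/2}+\|\mu-\mu'\|_{1-r}\big).
\end{equation}
The bound in $\mu$ follows from the bounds on $DU$ and $D^2U$. For the bound in time, let $\Phi=U(t)-U(t')$. Equation \eqref{master} gives $[\Phi]_{0,s+1}\le C_*|t-t'|$. The image of $\mu$ under $x\mapsto x+\lambda\sigma_j(x)$ equals $\mu-\lambda\dv(\sigma_j\mu)+O(\lambda^2)$ in $\Hb^{-r}$. So \eqref{taylor} gives $\|V^j\Phi\|_{s+1}\le C_*(|t-t'|/\lambda+\lambda)$, and we take $\lambda=|t-t'|^{1/2}$.

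Since $\Hb^{r-1}\subset C^2$, the coefficients of \eqref{FP} are bounded in $\Hb^{1-r}$. Thus $\E\|\mu_t-\mu_{t'}\|_{1-r}^2\le C_*|t-t'|$. By \eqref{holder}, the process $(V^jU(t,\mu_t))_{j\le\ell}$ has size at most $C_*$ in $(\Hb^{s+1})^\ell$. Apply Lemma \ref{average} to the forms $\|\sqrt2\sum_j\cos(2\pi jt/\delta)y_j\|^2_{s+1}$, whose mean is $\sum_j\|y_j\|^2_{s+1}$. With \eqref{C0}, this yields
\begin{equation}\label{modes}
\E\int_{t_0}^T\sum_j\|V^jU(t,\mu_t)\|_{s+1}^2\,dt\le C_0+C_*\sqrt\delta\le C_0+1 .
\end{equation}

Now define the lower semicontinuous function
\[
\gamma(t,\mu)=\sup\big\{\|DU(t,\mu)[\dv(\beta\mu)]\|_{s+1}:\ \|\beta\|_s\le1\big\}\le C_* .
\]
A vector field with $\|\beta\|_s\le1$ can be written as $\beta=\sum_ja_j\sigma_j+\beta'$, where $\sum_ja_j^2\le\eps^{-2}$ and $\beta'$ has only frequencies $|\xi|>M$. Then
\[
\|\dv(\beta'\mu)\|_{-r}\le C\|\beta'\|_\infty\le C_1\|\beta'\|_{s-1}\le C_1/M.
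\]
Therefore
\begin{equation}\label{reduction}
\gamma(t,\mu)\le\frac1\eps\Big(\sum_j\|V^jU(t,\mu)\|_{s+1}^2\Big)^{1/2}+\frac{C_1(K+1)}{M}.
\end{equation}
We will take $M_0\geq C_1(K+1)$. Then \eqref{modes} and \eqref{reduction} give
\begin{equation}\label{kato}
\E\int_{t_0}^T\gamma(t,\mu_t)^2\,dt\le C_2\qquad\text{for every starting point }(t_0,\mu).
\end{equation}

\medskip
\emph{Step 4: the derivative in the measure.} Let $\mu'\in\Pc$. Let $\mu'_t$ be the conditional law, given $W$, of the solution of \eqref{state} with initial law $\mu'$ at time $t_0$ and with $\alpha_t=b^U(t,X_t,\mu_t)$. The two flows $\mu_t$ and $\mu_t'$ have the \emph{same} drift. Hence $h_t=\mu_t'-\mu_t$ solves \eqref{lin} with $\varphi=0$ and $R_th=-\dv(b^U(t,\cdot,\mu_t)h)$. By \eqref{C0}, \eqref{small} and Lemma \ref{linear},
\begin{equation}\label{h}
\Big(\E\sup_t\|h_t\|_{-r}^4\Big)^{1/2}+\E\int_{t_0}^T\|h_t\|_{1-r}^2dt\le C\|\mu'-\mu\|_{-r}^2 .
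\end{equation}

For $\lambda\in[0,1]$, let $\mu^\lambda_t=\mu_t+\lambda h_t\in\Pc$. By Proposition \ref{ito} and \eqref{master}, $U(t,\cdot,\mu_t^\lambda)$ solves \eqref{backward} with $v=V_tU(t,\cdot,\mu_t^\lambda)$ and
\[
\varphi=H\big(\cdot,\nabla U(t,\cdot,\mu_t^\lambda),\mu_t^\lambda\big)
+DU(t,\mu_t^\lambda)\Big[\dv\Big(\big(b^U(t,\cdot,\mu_t^\lambda)-b^U(t,\cdot,\mu_t)\big)\mu_t^\lambda\Big)\Big].
\]
Differentiate at $\lambda=0$. The difference quotients converge boundedly in every $\Hb^k$. We find that $w_t=DU(t,\mu_t)[h_t]$ solves \eqref{backward} with
\[
v_t=-D^2U[h_t,S_t\mu_t]-DU[S_th_t],\qquad\varphi_t=\dot H_t+DU(t,\mu_t)[\dv(\dot b_t\mu_t)],
\]
where $\dot H_t=\nabla_pH\cdot\nabla w_t+DH[h_t]$ and $\dot b_t=\nabla_pb\,\nabla w_t+Db[h_t]$. By \eqref{C0},
\[
\|\dot H_t\|_s+\|\dot b_t\|_s\le C\big(\|w_t\|_{s+1}+\|h_t\|_{-r}\big).
\]
By the definition of $\gamma$, the second term of $\varphi_t$ has $\Hb^{s+1}$ norm at most $\gamma(t,\mu_t)\|\dot b_t\|_s$. So, with $C$ the constant of Lemma \ref{energy},
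\begin{equation}\label{drift}
C\|w\|_{s+1}^2-\nu\|w\|_{s+2}^2-2(w,\varphi)_{s+1}\le2C_3(1+\gamma)\big(\|w\|_{s+1}^2+\|h\|_{-r}^2\big).
\end{equation}

Let $\Gamma_t=C_3\int_{t_0}^t(1+\gamma(t',\mu_{t'}))\,dt'$ and $y=e^\Gamma w$. Then $y$ solves \eqref{backward} with $e^\Gamma v$ and $e^\Gamma\varphi+\dot\Gamma y$ in place of $v$ and $\varphi$. We have $\|y_t\|_{s+2}\le C_*\|h_t\|_{-r}$. The drift and the diffusion coefficient of $y$ are bounded in $\Hb^{s+2}$ by $C_*\|h_t\|_{1-r}$. By \eqref{h}, $y$ has size at most $C_*\|\mu'-\mu\|_{-r}$ in $\Hb^{s+2}$. Since $w_T=DG(\mu_T)[h_T]$, Lemma \ref{energy}, \eqref{drift} and \eqref{h} give
\begin{align}
\|w_{t_0}\|_{s+1}^2&\le\E\Big[Ce^{2\Gamma_T}\|h_T\|_{-r}^2+\int_{t_0}^T2\dot\Gamma_te^{2\Gamma_t}\|h_t\|_{-r}^2dt\Big]+C_*\sqrt\delta\,\|\mu'-\mu\|_{-r}^2\nonumber\\
&\le\Big(C\big(\E e^{4\Gamma_T}\big)^{1/2}+1\Big)\|\mu'-\mu\|_{-r}^2 .\label{almost}
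\end{align}

We bound $\E e^{4\Gamma_T}$ by Khasminskii's argument \cite{Kh}. Choose $\tau_0>0$ with $4C_3(\tau_0+\sqrt{C_2\tau_0})\le\frac12$. By \eqref{kato} and the Markov property, the increment of $4\Gamma$ over any interval of length at most $\tau_0$ has conditional mean at most $\frac12$, given the past. Writing its $n$-th power as an iterated integral shows that its $n$-th conditional moment is at most $n!\,2^{-n}$. Its conditional exponential moment is therefore at most $2$, and $\E e^{4\Gamma_T}\le2^{\lceil T/\tau_0\rceil}$.

Thus \eqref{almost} becomes $\|DU(t_0,\mu)[\mu'-\mu]\|_{s+1}\le C_4\|\mu'-\mu\|_{-r}$ for all $\mu,\mu'\in\Pc$. Integrating along segments, $U(t_0)$ is $C_4$-Lipschitz from $\Pc\subset\Hb^{-r}$ to $\Hb^{s+1}$. Compare its values at $\mu+\lambda(\mu'-\mu)$ and $\mu+\lambda(\mu''-\mu)$, and let $\lambda\to0$. This gives the same bound in the direction $\mu'-\mu''$. By density, $[U(t_0)]_{1,s+1}\le C_4$.

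The constants $C_0$, $C_1$ and $C_4$ do not depend on $K$. We may therefore take
\[
K=\max\big(1,C_0,C_4,[G]_{0,s+1},[G]_{1,s+1}\big),\qquad M_0=1+C_1(K+1).\qedhere
\]
\end{proof}

\subsubsection{End of the Proof}

Take $K$ and $M_0$ from Proposition \ref{apriori}, and fix $M\ge M_0$. All the norms $|\sigma|_k$ are bounded independently of $\delta$. So the time $\tau$ of Proposition \ref{local} can be chosen independently of $\delta$. Let $T_i=(T-i\tau)^+$ for $0\le i\le\lceil T/\tau\rceil$.

Set $c^0_{n,k}=[G]_{n,k}$. Given $(c^i_{n,k})$, let $(c_{n,k}^{i+1})$ be the bounds that Proposition \ref{local} provides for terminal values which satisfy its hypothesis and the bounds $(c^i_{n,k})$. Put $c_{n,k}=\max_{i\le\lceil T/\tau\rceil}c^i_{n,k}$. These numbers do not depend on $\delta$. Let $\delta_0$ be given by Proposition \ref{apriori} for this family, and let $\delta\le\delta_0$.

Suppose that $U$ has been constructed on $[T_i,T]$ and satisfies the hypotheses of Proposition \ref{apriori} there. Suppose also that
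\[
[U(T_i)]_{0,s+1}\le K,\qquad[U(T_i)]_{1,s+1}\le K,\qquad[U(T_i)]_{n,k}\le c^i_{n,k}.
\]
This is true for $i=0$. Proposition \ref{local} extends $U$ to $[T_{i+1},T]$, with \eqref{ball} and the bounds $c_{n,k}^{i+1}$ on the new interval. The time derivatives match at $T_i$ because of \eqref{master}. Proposition \ref{apriori} applies to the extension and restores the bound $K$ at $T_{i+1}$. After finitely many steps we reach time $0$. Uniqueness is part of Proposition \ref{local}. This proves Theorem \ref{main}.\qed

\section{Mean Field Games without Monotonicity}\label{secmfg}

In the last two sections, $\sigma$ and $U$ are fixed as in Theorem \ref{main}, and constants may depend on them.

\subsection{Problem Formulation}

In addition to {\bf (H)}, we assume the following.

\medskip
\noindent{\bf (H1)} $H(x,p,\mu)=\sup_{a\in\R^d}\{-a\cdot p-L(x,a,\mu)\}$ and $b=-\nabla_pH$, where $L$ is continuous and $a\mapsto L(x,a,\mu)-\lambda_0|a|^2$ is convex for some $\lambda_0>0$.
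\medskip

Then
\begin{equation}\label{gap}
L(x,a,\mu)+a\cdot p+H(x,p,\mu)\ge\lambda_0|a-b(x,p,\mu)|^2,
\end{equation}
and the left side vanishes at $a=b(x,p,\mu)$.

Consider a filtered probability space with an $\F$-Brownian motion $(B,W)$ and an $\Fc_0$-measurable initial state $X_0$. A control is an $\F$-progressive process $\alpha$ with $\E\int_0^T|\alpha_t|^2dt<\infty$, and its state $X$ solves \eqref{state}. Given a random flow $(\mu_t)$, its cost is
\[
J(\alpha)=\E\Big[\int_0^TL(X_t,\alpha_t,\mu_t)\,dt+G(X_T,\mu_T)\Big].
\]

\begin{Definition}
A \emph{weak equilibrium} from $\mu_0\in\Pc$ consists of such a space, a subfiltration $\G$, a continuous $\G$-adapted flow $(\mu_t)$ starting at $\mu_0$, and a control $\alpha$, such that:
\begin{itemize}
\item $W$ is $\G$-adapted, $\Fc_t$ and $\Gc_T$ are conditionally independent given $\Gc_t$, and $B$ is a Brownian motion for the filtration $(\Fc_t\vee\Gc_T)_t$;
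\item $\mu_t=\mathrm{Law}(X_t\,|\,\Gc_t)$ for each $t$;
\item $\alpha$ minimizes $J$ when $(\mu_t)$ and $X_0$ are held fixed.
\end{itemize}
\end{Definition}

The filtration $\G$ may contain common randomness other than $W$.

\subsection{Verification Theorem}

\begin{Theorem}\label{verif}
Assume {\bf (H)} and {\bf (H1)}. For each $\mu_0\in\Pc$ there is an equilibrium in which $\G$ is generated by $W$. In every weak equilibrium, $\alpha_t=b^U(t,X_t,\mu_t)$ almost everywhere, and $(\mu_t)$ is the pathwise unique solution of \eqref{FP} with $\beta=b^U$.
\end{Theorem}

\begin{proof}
Consider a weak equilibrium and put $\Delta_t=\alpha_t-b^U(t,X_t,\mu_t)$. Apply It\^o's formula to $\delta_{X_t}\in\Hb^{-r}$ and condition on $\Gc_T$. This shows that $\mu_t$ solves \eqref{FP} with $\beta=b^U$ and the additional drift
\[
\varphi_t=-\E[\dv(\Delta_t\delta_{X_t})\,|\,\Gc_t].
\]
Let $\psi_t=DU(t,\mu_t)[\varphi_t]$. Then $\|\psi_t\|_{C^1}\le C\,\E[|\Delta_t|\,|\,\Gc_t]$. For any control $\alpha'$ with state $X'$, Proposition \ref{ito} and \eqref{master} give
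\begin{equation}\label{cost}
J(\alpha')=\E\,U(0,X_0,\mu_0)+\E\int_0^T\big(\Theta_t(X_t',\alpha_t')+\psi_t(X'_t)\big)dt .
\end{equation}
Here $\Theta_t(x,a)$ is the left side of \eqref{gap} at $p=\nabla U(t,x,\mu_t)$ and $\mu=\mu_t$.

Suppose that $\Delta=0$ a.e.\ on $[t_1,T]$, which is trivially true for $t_1=T$. Let $t_0=(t_1-\tau)^+$ and $\mathcal D=\E\int_{t_0}^{t_1}|\Delta_t|^2dt$. Let $\alpha'$ equal $\alpha$ before $t_0$ and the feedback $b^U(t,X'_t,\mu_t)$ afterwards. Lifting the states to $\R^d$, the usual stability estimate gives $\E|X_t-X'_t|^2\le C\tau\mathcal D$ on $[t_0,t_1]$. After $t_1$, the integrand in \eqref{cost} vanishes for both controls. So $J(\alpha)\le J(\alpha')$ implies
\[
\lambda_0\mathcal D\le\E\int_{t_0}^{t_1}\big(\psi_t(X'_t)-\psi_t(X_t)\big)dt\le C\tau\mathcal D .
\]
If $\tau<\lambda_0/C$, then $\mathcal D=0$. Backward induction gives $\Delta=0$ on $[0,T]$, and Lemma \ref{flow} identifies $(\mu_t)$.

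Conversely, take the strong solution of the conditional McKean--Vlasov equation with drift $b^U$. Then \eqref{cost} holds with $\psi=0$, and \eqref{gap} shows that the feedback $b^U$ is optimal.
\end{proof}

\section{Convergence of Closed-Loop Nash Equilibria}\label{secnash}

\subsection{Problem Formulation}

Let $A\subset\R^d$ be a closed ball containing the range of $b^U$. Let $B^1,\dots,B^N,W$ be independent Brownian motions, with completed natural filtration $\F$. Let
\[
dX^i_t=\sqrt{2\nu}\,dB^i_t+\sigma(t,X^i_t)\,dW_t,\qquad X_0^i=x_i,\qquad\mu_t^N=\frac1N\sum_i\delta_{X^i_t}.
\]
The filtration $\F$ is also generated by the states and $W$. A closed-loop strategy is an $A$-valued $\F$-progressive process, so it may depend on the whole past of all players. For a profile $\alpha=(\alpha^1,\dots,\alpha^N)$, let $\P^\alpha$ be the Girsanov measure under which $W$ and the processes $B^{i,\alpha}=B^i-(2\nu)^{-1/2}\int_0^\cdot\alpha^i_tdt$ are independent Brownian motions. The cost of player $i$ is
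\[
J^i(\alpha)=\E^\alpha\Big[\int_0^TL(X^i_t,\alpha^i_t,\mu^N_t)\,dt+G(X^i_T,\mu^N_T)\Big].
\]
The profile is a \emph{$\varrho$-Nash equilibrium} if no player can lower their cost by more than $\varrho$ by changing only their own strategy.

\subsection{Rate of Convergence}

\begin{Theorem}\label{nash}
Assume {\bf (H)} and {\bf (H1)}. There is $C$ such that, for all $N$, all initial states and all $\varrho\in[0,1]$, every $\varrho$-Nash equilibrium satisfies, for each $i$,
\begin{equation}\label{rate1}
|J^i(\alpha)-U(0,x_i,\mu_0^N)|^2+\E^\alpha\int_0^T|\alpha_t^i-b^U(t,X_t^i,\mu_t^N)|^2dt\le C\big(N^{-2}+\varrho\big).
\end{equation}
If $(\mu_t)$ is the mean field equilibrium from $\mu_0$ driven by the same $W$, then
\begin{equation}\label{rate2}
\sup_t\E^\alpha\|\mu_t^N-\mu_t\|_{-r}^2\le C\big(\|\mu_0^N-\mu_0\|_{-r}^2+N^{-1}+\varrho\big).
\end{equation}
Moreover, the profile $\alpha^i_t=b^U(t,X_t^i,\mu_t^N)$ is a $C/N$-Nash equilibrium.
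\end{Theorem}

\begin{proof}
We work under $\P^\alpha$ and omit the arguments $(X^i_t,\mu^N_t)$.

\emph{Step 1: best responses.} Let $H_A(p)=\max_{a\in A}\{-a\cdot p-L(a)\}$, with maximizer $\hat a(p)$. Both functions are Lipschitz in $p$. For $a\in A$, \eqref{gap} holds with $(H_A,\hat a)$ in place of $(H,b)$. Girsanov's transformation preserves the martingale representation property. So the backward equation with Lipschitz driver
\[
dY^i_t=\big(H_A(P_t^i)+\alpha_t^i\cdot P_t^i\big)dt+\sqrt{2\nu}\,P^i_t\cdot dB_t^{i,\alpha}+d\mathcal M_t^i,\qquad Y^i_T=G(X^i_T,\mu^N_T),
\]
has a unique square integrable solution \cite{EPQ}. Here $\mathcal M^i$ is a stochastic integral with respect to the other Brownian motions. For any strategy $\tilde\alpha^i$, with $\tilde\alpha=(\tilde\alpha^i,\alpha^{-i})$,
\[
J^i(\tilde\alpha)=Y_0^i+\E^{\tilde\alpha}\int_0^T\big(L(\tilde\alpha^i_t)+\tilde\alpha_t^i\cdot P_t^i+H_A(P^i_t)\big)dt .
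\]
Comparing the choices $\tilde\alpha^i=\alpha^i$ and $\tilde\alpha^i=\hat a(P^i)$, we obtain
\begin{equation}\label{best}
\lambda_0\,\E^\alpha\int_0^T|\alpha_t^i-\hat a(P_t^i)|^2dt\le J^i(\alpha)-Y_0^i\le\varrho .
\end{equation}

\emph{Step 2: comparison with $U$.} Let $\bar Y_t^i=U(t,X_t^i,\mu^N_t)$ and $p^i_t=\nabla U(t,X_t^i,\mu_t^N)$. By the choice of $A$, we have $H(p^i)=H_A(p^i)$ and $b^U=\hat a(p^i)$. Put $\Delta^i=\alpha^i-\hat a(p^i)$. The empirical measure solves \eqref{FP}, with $\beta=b^U$, up to the additional terms
\begin{equation}\label{extra}
-\frac1N\sum_j\dv(\Delta_t^j\delta_{X_t^j})\,dt-\frac{\sqrt{2\nu}}N\sum_j\nabla\delta_{X_t^j}\cdot dB_t^{j,\alpha}.
\end{equation}
Proposition \ref{ito} and \eqref{master} therefore give
\begin{equation}\label{Ybar}
d\bar Y_t^i=\big(H_A(p^i_t)+\alpha_t^i\cdot p_t^i+\mathcal E^i_t\big)dt+\big(\sqrt{2\nu}\,p_t^i+O(1/N)\big)\cdot dB^{i,\alpha}_t+d\bar{\mathcal M}_t^i,
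\end{equation}
where $\bar{\mathcal M}^i$ is orthogonal to $B^{i,\alpha}$ and $|\mathcal E^i|\le\frac CN(1+\sum_j|\Delta^j|)$. The difference $Y^i-\bar Y^i$ vanishes at $T$. Apply It\^o's formula to its square and use Young's inequality. For every $\theta\in(0,1]$,
\[
\E^\alpha|Y^i_t-\bar Y^i_t|^2+\frac\nu2\,\E^\alpha\!\int_t^T|P^i-p^i|^2
\le\frac{C}{N^2}+\frac C\theta\,\E^\alpha\!\int_t^T|Y^i-\bar Y^i|^2+\frac\theta N\sum_j\E^\alpha\!\int_t^T|\Delta^j|^2 .
\]
By \eqref{best}, $\E^\alpha\int_t^T|\Delta^j|^2\le C\varrho+C\,\E^\alpha\int_t^T|P^j-p^j|^2$. Take the maximum over $i$, choose $\theta$ small, and apply Gronwall's lemma. This bounds $|Y_0^i-\bar Y_0^i|^2$ and $\E^\alpha\int_0^T|\Delta^i|^2$ by $C(N^{-2}+\varrho)$. With \eqref{best}, we obtain \eqref{rate1}.

\emph{Step 3: the remaining claims.} The difference $\mu^N-\mu$ solves \eqref{lin}, with $R_t$ as in the proof of Lemma \ref{flow}, up to the terms \eqref{extra}. The martingale in \eqref{extra} is orthogonal to $W$, and its quadratic variation in $\Hb^{-r}$ is at most $CT/N$. It\^o's formula for $\|\mu^N_t-\mu_t\|_{-r}^2$, together with \eqref{coercive}, \eqref{rate1} and Gronwall's lemma, gives \eqref{rate2}.

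Finally, \eqref{Ybar} holds for every profile. If $\Delta^j=0$ for all $j\ne i$, then $|\mathcal E^i|\le C/N$. Hence $J^i\ge U(0,x_i,\mu_0^N)-C/N$ whatever player $i$ does, and $J^i\le U(0,x_i,\mu_0^N)+C/N$ when $\Delta^i=0$ too. This proves the last assertion.
\end{proof}

\end{document}
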